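\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newenvironment{proof}{\vspace{1ex}\noindent{\it Proof.}\hspace{0.5em}}{\hfill$\Box$\vspace{1ex}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\zz}{\boldsymbol{\zeta}}
\newcommand{\Fr}{\mathcal{F}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Non-abelian reciprocity and a Fontaine--Mazur theorem for fundamental groups}
\author{Claude}
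\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Kim's non-abelian reciprocity law asks whether local points of a variety are global when their Galois-theoretic invariants are. We ask the same question about the curve itself. Let $F$ be any number field, and let its Galois group act by outer automorphisms on the pro-$p$ fundamental group of an affine hyperbolic orbicurve of genus zero, respecting inertia. Using the recently announced $p$-adic Schanuel theorem, we show that the action comes from an orbicurve over $F$ if and only if it is unramified almost everywhere and comes from an orbicurve at each place above $p$. This covers punctured elliptic and hyperelliptic curves with their involution. No automorphic forms are used.
\end{abstract}

\noindent\textbf{Keywords}: Diophantine geometry, Non-abelian reciprocity, Fundamental groups, $p$-adic logarithms\\
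\textbf{Mathematics Subject Classification}: 11G30, 14H30, 11J85

\tableofcontents

\section*{Introduction}

Let $F\subseteq\Qb$ be a number field with absolute Galois group $\Gamma_F$, and let $p$ be a prime. For a smooth variety $X$ over $F$ with a rational point, subject to mild cohomological conditions, Kim \cite{K} constructs a set $X(\A_F)_\infty$ lying between $X(F)$ and $X(\A_F)$. Overkamp \cite{O} identifies it with the set $X(\A_F)^{\mathrm{Nil}}$ cut out by nilpotent torsors of odd order. Its elements are the families of local points whose classes in the cohomology of the nilpotent fundamental group come from a global class. The hope behind the construction is that, on a hyperbolic curve, such a family comes from a rational point.

This is an existence statement of the kind conjectured by Fontaine and Mazur \cite{FM}: a global Galois-theoretic object which is geometric locally should be geometric. We prove such a statement in a setting where no variety over $F$ is given in advance.

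Fix $r\geq3$ and $e_1,\dots,e_r\in\{p,p^2,\dots\}\cup\{\infty\}$ with $e_r=\infty$ and $\sum(1-1/e_i)>2$. Consider the pro-$p$ group
$$\Delta=\langle\gamma_1,\dots,\gamma_r\mid \gamma_1\cdots\gamma_r=1,\ \gamma_i^{e_i}=1\text{ if }e_i<\infty\rangle .$$
It is the geometric pro-$p$ fundamental group of a projective line with $r$ marked points of orders $e_i$, where order $\infty$ means a puncture. Let $\chi$ be the $p$-adic cyclotomic character. We call a continuous homomorphism $\rho\colon\Gamma_F\to\Out(\Delta)$ \emph{peripheral} if each $\rho(\sigma)$ sends each $\gamma_i$ to a conjugate of some $\gamma_j^{\chi(\sigma)}$. It is \emph{geometric} over an extension $k$ of $F$ if its restriction to $k$ is the outer Galois action of such an orbicurve over $k$; see Definition \ref{geometric}.

\begin{theorem}
{\rm(Theorem \ref{main})} Let $\rho\colon\Gamma_F\to\Out(\Delta)$ be peripheral. Then $\rho$ is geometric over $F$ if and only if it is unramified outside finitely many places and geometric over $F_v$ for every $v\mid p$.
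\end{theorem}

For $p=2$ and orders $(2,\dots,2,\infty)$, this produces elliptic curves and hyperelliptic Jacobians of any dimension with a prescribed Tate module, over any number field (Corollary \ref{hyper}). Taking a section of the fundamental group as an extra puncture, we also find that Kim's set projects onto $X(F)$ at every odd finite place, for every hyperbolic curve $X$ of genus zero (Corollary \ref{kim}).

Two limitations should be stated at once. First, the proof uses the $p$-adic Schanuel conjecture, whose proof was announced by OpenAI in December 2026 \cite{OAI}; it is stated as Theorem \ref{schanuel}. That work has not been refereed and we have not checked it. A reader who prefers may regard it as a hypothesis in Sections 3 and 4. Second, we need at least one puncture. The conjectures of Kim \cite{K} and Stoll \cite{S} for proper curves remain open.

By Mochizuki \cite{M}, a hyperbolic curve is determined by the outer Galois action on its pro-$p$ fundamental group. The question here is which actions occur. Earlier existence theorems in this direction depend on special base fields. They use either the finiteness of unit groups (Stix \cite{St}) or modularity (Helm and Voloch \cite{HV}, Steklov \cite{Ste}). Over general number fields, Patrikis, Voloch and Zarhin \cite{PVZ} assume the Fontaine--Mazur conjecture among others.

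Several ideas are borrowed. Nakamura \cite{N} recovered cross-ratios from the fundamental group as Kummer classes. Anderson and Ihara \cite{AI} showed that the cross-ratios on all covers of genus zero control the Galois action, and Proposition \ref{rigidity} is a variant of their result. Poonen \cite{P} and Triantafillou \cite{T} applied Skolem's $p$-adic method on Kummer covers. Splitting logarithms of units by Artin representations is familiar from work on Leopoldt's conjecture \cite{J}, and independence of logarithms is applied to the anabelian geometry of number fields in \cite{An}.

\section{Orbicurves and cross-ratios}

An \emph{orbicurve} $U$ over a field $k$ of characteristic zero will mean a smooth projective curve of genus zero with $r$ distinct geometric points, labelled by $e_1,\dots,e_r$ and permuted by Galois compatibly with the labels. We write $\pi_1(\overline U)$ for the group of the largest pro-$p$ cover over $\overline k$ which is unramified away from these points and whose ramification indices divide the labels. Fix a generator $\zz$ of $\Z_p(1)=\varprojlim\mu_{p^n}(\Qb)$.

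\begin{definition}\label{geometric}
Let $k$ be an algebraically closed field with an embedding $g\colon\Qb\to k$. A \emph{realization} of $\Delta$ over $(k,g)$ is an orbicurve $U$ over $k$ with an outer isomorphism $\Delta\to\pi_1(U)$ taking the $\gamma_i$ to the inertia generators determined by $g\zz$ at the $r$ marked points.

A peripheral $\rho$ is \emph{geometric} over an extension $k$ of $F$ if, for an $F$-embedding $\Qb\to\overline k$, there are an orbicurve $U$ over $k$ and a realization on $\overline U$ which is compatible with the outer actions of $\Gal(\overline k/k)$.
\end{definition}

The \emph{inertia groups} of $\Delta$ are the conjugates of the closed subgroups $I_i=\langle\gamma_i\rangle$. We use the standard facts that $\Delta$ has trivial centre and that a point of the universal pro-$p$ cover above a marked point is determined by its stabilizer. In particular, each inertia group is its own normalizer.

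In a realization, an open subgroup $H\subseteq\Delta$ corresponds to a branched cover $Y_H$ of the projective line. Its points above the marked points correspond to the $H$-conjugacy classes of inertia groups $I$ of $\Delta$. We call these classes the \emph{points of $H$}, and \emph{cusps} if $I$ is infinite. The ramification index is $[I:I\cap H]$, so the genus of $Y_H$ depends only on $H$.

Suppose $H$ has genus zero and $b$ is a cusp. Then $H$ is the free pro-$p$ product of procyclic groups $C_a=I_a\cap H$, one for each point $a\neq b$, for suitable representatives $I_a$. Let $\phi_a\colon H\to C_a$ be the projection. The inverse image of an open subgroup of $C_a$ has genus zero, since it defines a cyclic cover branched at most at $a$ and $b$.

A \emph{frame} is a $\Delta$-conjugacy class of tuples $\omega=(H;a,b,c,d)$, with $H$ of genus zero and $a,b,c,d$ distinct points of $H$. It is \emph{cuspidal} if $a,b,c$ are cusps. Let $\Fr$ be the set of frames. A realization over $k$ defines a \emph{cross-ratio function}
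$$x\colon\Fr\to k\setminus\{0,1\},\qquad x(\omega)=f(d),$$
where $f$ is the coordinate on $Y_H$ with values $0,\infty,1$ at $a,b,c$.

\begin{lemma}\label{cuspidal}
For each frame $\omega$ there are cuspidal frames $\omega_1,\dots,\omega_s$ and a rational function $R$ over $\Q$ such that $x(\omega)=R(x(\omega_1),\dots,x(\omega_s))$ in every realization.
\end{lemma}

\begin{proof}
Let $\omega=(H;a,b,c,d)$. By hyperbolicity, at least three points of $H$ have $I\cap H\neq1$. If $H$ has one cusp, a cyclic cover of degree $p$ branched at two other such points has $p$ cusps. If it has two cusps, a cyclic cover of degree $p$ branched at one cusp and one such point of finite order has $p+1$ cusps. So $H$ contains a subgroup $H'$ of genus zero with at least three cusps.

The divisor of $f$ on $Y_{H'}$ is supported on points of $H'$ and is determined by the group theory. Hence $f(d)/f(c)$ is a fixed product of cross-ratios on $Y_{H'}$. Three cusps fix a coordinate on $Y_{H'}$, and its values at the other points are cross-ratios of cuspidal frames.
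\end{proof}

\begin{proposition}\label{rigidity}
Two realizations over $(k,g)$ with the same cross-ratio function are related by a unique isomorphism of orbicurves.
\end{proposition}

\begin{proof}
The frames with $H=\Delta$ show that there is exactly one isomorphism matching the marked points. After this identification, the realizations differ by an automorphism $\varepsilon$ of $\Delta$ which sends each $\gamma_i$ to a conjugate of itself and preserves $x$. We must show that $\varepsilon$ is inner.

Let $H$ have genus zero. There is an isomorphism $Y_H\to Y_{\varepsilon H}$ sending each point $[I]$ to $[\varepsilon I]$. It commutes with the projections to the line, because the two resulting maps have the same fibres, as divisors, over at least three points. It is therefore induced by an element of $\Delta$. This proves:
\begin{equation}\label{star}
\text{some representative of the outer class of $\varepsilon$ fixes $H$ and all its points.}
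\end{equation}

Fix distinct $i,j<r$, and put $I=I_i$ and $J=I_j$. Call the $\Delta$-conjugates of the pair $(I,J)$ \emph{edges}, and those of $(\varepsilon I,\varepsilon J)$ \emph{$\varepsilon$-edges}. The \emph{ends in $H$} of a pair are the two points of $H$ it defines. By (\ref{star}), for every $H$ of genus zero, every $\varepsilon$-edge has the same ends in $H$ as some edge. We claim that $\varepsilon$-edges are edges. Suppose not.

Say that $(H,t)$ is \emph{admissible} if $H$ has genus zero, $t\in H$, the pair $(I,tJt^{-1})$ is an $\varepsilon$-edge, and every edge with the same ends in $H$ as $(I,J)$ is $H$-conjugate to $(I,J)$. Then $t\neq1$. There is an admissible pair with $H=\Delta$. For each $H$ we use the free product decomposition given by a cusp $b$ above the $r$-th marked point, so that $b$ is not an end of $(I,J)$.

Let $(H,t)$ be admissible and let $a\neq b$ be a point which is not an end. We show that $\phi_a(t)=1$. Let $H'$ be the inverse image under $\phi_a$ of any open subgroup of $C_a$; it is normal in $H$ and contains $I\cap H$ and $J\cap H$. Some edge has the same ends in $H'$ as $(I,tJt^{-1})$. By admissibility it has the form $h(I,J)h^{-1}$ with $h\in H$. Comparing first ends gives $h\in H'(I\cap H)=H'$. Comparing second ends gives $t\in H'h(J\cap H)=H'$, as required. It follows that
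\begin{equation}\label{normalize}
uts\in[H,H]\quad\text{for some }u\in I\cap H,\ s\in J\cap H,
\end{equation}
and $(H,uts)$ is again admissible.

Let the \emph{depth} of $(H,t)$ be the largest $n$ such that $t-1$ lies in the $n$-th power of the augmentation ideal of $\mathbf F_p[[H]]$. Choose an admissible pair with $t\in[H,H]$ and minimal depth $n$. We have
$$\mathbf F_p[[H]]=\mathbf F_p\langle\!\langle X_a:a\neq b\rangle\!\rangle\big/\big(X_a^{|C_a|}:C_a\text{ finite}\big),$$
where $1+X_a$ generates $C_a$. Choose $a$ such that $X_a$ occurs in the part of degree $n$ of $t-1$, and put $H'=\phi_a^{-1}(C_a^p)$. Then $t\in H'$. An edge with the same ends in $H'$ as $(I,J)$ is $h(I,J)h^{-1}$ with $h\in H'(I\cap H)\cap H'(J\cap H)$. One of $I\cap H$ and $J\cap H$ lies in $H'$, so $h\in H'$. Thus $(H',t)$ is admissible.

By (\ref{normalize}), $uts\in[H',H']$ for some $u\in I\cap H'$ and $s\in J\cap H'$. Since $t\in[H,H]$ and $H^{\mathrm{ab}}=\prod C_a$, we get $u=s=1$. So $t\in[H',H']$. No element of $H'$ has a linear term in $X_a$. Hence $X_a$ does not occur in degree $n$ in the $n$-th power of the augmentation ideal of $H'$. The depth of $(H',t)$ is therefore less than $n$. This contradiction proves the claim.

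By the claim we may assume that $\varepsilon$ fixes $I_1$ and $I_2$. For $2<j<r$, write $\varepsilon I_j=tI_jt^{-1}$. The claim gives $t\in I_1I_j\cap I_2I_j$, and looking in $\Delta^{\mathrm{ab}}$ shows that $t\in I_j$. So $\varepsilon$ fixes $I_1,\dots,I_{r-1}$. As it is trivial on $\Delta^{\mathrm{ab}}$, it fixes their generators, and $\varepsilon=1$.
\end{proof}

\section{The Galois action on frames}

Fix $\Qb\subseteq\Qb_p$ and put $\Gamma=\Gal(\Qb/\Q)$. Let $\ord$ and $\log$ be the valuation and logarithm on $\Qb_p^\times$, with $\ord p=1$ and $\log p=0$. Until Theorem \ref{main}, $\rho$ is peripheral, geometric over $F_v$ for each $v\mid p$, and unramified outside a finite set $S$ of rational primes containing $p$.

The group $\Gamma_F$ acts on $\Fr$ through $\rho$, with finite orbits. For each $v\mid p$, choose $g_v\in\Gamma$ such that $g_v\colon F\to\Qb_p$ induces $v$. Choose also a Galois-compatible realization $U_v$ over $(\Qb_p,g_v)$, with cross-ratio function $x_v$. Every $g\in\Gamma$ has the form $\delta g_v\sigma$ for a unique $v$, with $\delta\in\Gal(\Qb_p/\Q_p)$ and $\sigma\in\Gamma_F$. Put
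$$x_g(\omega)=\delta\big(x_v(\sigma\omega)\big).$$
This is well defined because $x_v$ is equivariant for the local Galois group. It is the cross-ratio function of a realization over $(\Qb_p,g)$. Since $x_{g\sigma}(\omega)=x_g(\sigma\omega)$, we obtain a single function
$$x\colon\ \Gamma\times^{\Gamma_F}\Fr\to\Qb_p,\qquad [g,\omega]\mapsto x_g(\omega).$$
Our aim is to show that $x$ has algebraic values and is $\Gamma$-equivariant.

\begin{definition}
Let $\Omega$ be a finite continuous $\Gamma$-set. A function $w\colon\Omega\to\Qb_p^\times$ \emph{satisfies reciprocity} if there are finitely many $\Gamma$-equivariant maps $\epsilon_i$ from $\Omega$ to the $S$-units of $\Qb$, and $\alpha_i\in\Q_p$, such that
$$\log w=\sum\alpha_i\log\epsilon_i,\qquad\ord w=\sum\alpha_i\ord\epsilon_i .$$
\end{definition}

\begin{proposition}\label{recip}
The function $x$ satisfies reciprocity on every $\Gamma$-orbit of cuspidal frames.
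\end{proposition}

\begin{proof}
Since $\Delta$ has trivial centre, $\rho$ defines an extension $1\to\Delta\to\Pi\to\Gamma_F\to1$. Let $\omega=(H;a,b,c,d)$ be cuspidal, with stabilizer $\Gamma_L\subseteq\Gamma_F$. Let $\Pi_\omega\subseteq\Pi$ consist of the elements normalizing $H$ and fixing the four points. An automorphism of the line with three fixed points is trivial, so $\Pi_\omega$ is an extension of $\Gamma_L$ by $H$.

Identify $C_a$ with $\Z_p(1)$ by sending its distinguished generator to $\zz$. As $\rho$ is peripheral, $\phi_a\colon H\to\Z_p(1)$ is $\Pi_\omega$-equivariant. Hence $\Pi_\omega/\ker\phi_a$ is an extension of $\Gamma_L$ by $\Z_p(1)$. The normalizers of inertia groups at $c$ and at $d$ give two splittings of it, up to conjugacy. Their difference is a class
$$\kappa_\omega\in H^1(\Gamma_L,\Z_p(1))=\varprojlim L^\times/(L^\times)^{p^n}.$$
The construction gives $\kappa_{\sigma\omega}=\sigma\kappa_\omega$ for $\sigma\in\Gamma_F$.

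The kernel of $\rho$ lifts isomorphically to the centralizer of $\Delta$ in $\Pi$, which lies in both normalizers. So $\kappa_\omega$ vanishes on $\ker\rho$, and its valuations outside $S$ are zero. By finiteness of the class group, $\kappa_\omega\in\mathcal O_L[1/S]^\times\otimes\Z_p$.

At a place above $p$, the map $\phi_a$ is induced by the coordinate $f\colon Y_H\setminus\{a,b\}\to\mathbf G_m$, and the two splittings are those of the points $f(c)=1$ and $f(d)$. So, with the difference taken in the appropriate order, the localization of $\kappa_\omega$ at the embedding $g\colon L\to\Qb_p$ is the Kummer class of $x_g(\omega)$. The orbit of $[1,\omega]$ is the set of these embeddings. Applying $\log$ and $\ord$ gives the result.
\end{proof}

On one orbit this condition may be empty, since there may be many $S$-units. It becomes strong in Kummer towers. Let $N=p^n$, and let $H_n=\phi_a^{-1}(N\Z_p(1))$, which defines the cover given by $f^{1/N}$. It has one point above each of $a$ and $b$. Let $\mathcal K_n(\omega)$ be the set of cuspidal frames $(H_n;a,b,c',d')$ with $c'$ above $c$ and $d'$ above $d$. The deck group acts on $d'$, and makes $\mathcal K_n(\omega)$ a $\mu_N$-torsor over $L$. By construction its class is $\kappa_\omega$ modulo $N$.

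Let $\Omega$ be the $\Gamma$-orbit of $[1,\omega]$ and put $\Omega_n=\Gamma\times^{\Gamma_L}\mathcal K_n(\omega)$. Let $\zeta\in\mu_N$ act on $\Omega_n$ by $\zeta[g,\eta]=[g,g^{-1}(\zeta)\eta]$. For $\eta\in\Omega_n$ with image $\omega'\in\Omega$, we then have
\begin{equation}\label{tower}
g(\zeta\eta)=g(\zeta)\,g\eta,\qquad x(\zeta\eta)=\zeta\,x(\eta),\qquad x(\eta)^N=x(\omega').
\end{equation}
Exchanging the first and third points of a frame replaces $x$ by $1-x$. So $1-x$ satisfies reciprocity on $\Omega_n$. Let $M_n\subseteq\Q[\Omega_n]$ be the $\Gamma$-submodule spanned by the elements $[\xi\eta]-[\eta]$ with $\xi\in\mu_p$. Finally, define
$$h(\omega)=\frac1{|\Omega|}\sum_{\omega'\in\Omega}\ord x(\omega')=\int_\Gamma\ord x_g(\omega)\,dg .$$

Let $V_S$ be the group of $S$-units of $\Qb$, tensored with $\Q$. Representations of $\Gamma$ will have coefficients in $\Qb$, with trivial action on the coefficients. For an irreducible Artin representation $W$, put $u(W)=\dim\Hom_\Gamma(W,V_S\otimes\Qb)$. If $c\in\Gamma$ is a complex conjugation and $D_q$ is a decomposition group at $q$, Dirichlet's unit theorem gives
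\begin{equation}\label{dirichlet}
u(W)\leq\dim W^{c}+\sum_{q\in S}\dim W^{D_q}.
\end{equation}

\begin{lemma}\label{few}
Suppose $h(\omega)\neq0$. For large $n$, every irreducible constituent $W$ of $M_n\otimes\Qb$ satisfies
$$u(W)\leq\Big(1-\frac1{4|\Omega|}\Big)\dim W.$$
\end{lemma}

\begin{proof}
Let $K$ be the Galois closure of $L$ over $\Q$, and let $\Theta=\Gal(\Qb/K(\mu_{p^\infty}))$. This normal subgroup of $\Gamma$ acts on the fibre of $\Omega_n$ over $\omega'$ by translations. It does so through the homomorphism $k_{\omega'}\colon\Theta\to\Z_p(1)$ given by the corresponding conjugate of $\kappa_\omega$.

The sum $\sum_{\omega'}k_{\omega'}$ is the restriction of the norm of $\kappa_\omega$ to $\Q$. That norm has valuation $|\Omega|h(\omega)\neq0$ at $p$. Since $H^1(\Gamma/\Theta,\Q_p(1))=0$, the sum is non-zero. Hence the $k_{\omega'}$, which are conjugate, are all non-zero. Also $k_{\omega_0}+k_{c\omega_0}\neq0$ for some $\omega_0\in\Omega$.

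On $M_n\otimes\Qb$, the group $\Theta$ acts through the characters $jk_{\omega'}\bmod N$ with $j\in(\Z/N)^\times$. An element $g\in\Gamma$ carries $jk_{\omega'}$ to $\chi(g)^{-1}jk_{g\omega'}$. By Clifford theory, $W|_\Theta$ is a sum over one $\Gamma$-orbit $O$ of these characters, with equal multiplicities.

The orders of the characters tend to infinity with $n$, and $\chi(D_q\cap\Gamma_K)$ is open in $\Z_p^\times$. So the sizes of the $D_q$-orbits in $O$ tend to infinity, and $\dim W^{D_q}/\dim W\to0$ uniformly in $W$.

For large $n$, the element $c$ fixes none of the characters $jk_{\omega_0}$. As $\Gamma$ is transitive on $\Omega$, these make up a proportion at least $1/|\Omega|$ of $O$. Hence $\dim W^c\leq(1-\frac1{2|\Omega|})\dim W$. Now apply (\ref{dirichlet}).
\end{proof}

\section{Reciprocity and algebraicity}

Put $V=\Qb^\times\otimes\Q$ and $V_p=\Qb_p^\times\otimes\Q$. A function $w\colon\Omega\to\Qb_p^\times$ extends linearly to $w\colon\Q[\Omega]\to V_p$. Transcendence theory enters only through the following proposition, which is proved in the Appendix.

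\begin{proposition}\label{logs}
Let $w\colon\Omega\to\Qb_p^\times$ satisfy reciprocity, and let $t$ be the transcendence degree of $\Q(w(\Omega))$. Let $m\geq1$ be an integer, and let $M\subseteq\Q[\Omega]$ be a $\Gamma$-submodule such that $u(W)\leq(1-1/m)\dim W$ for every irreducible constituent $W$ of $M\otimes\Qb$. Then:\\
(i) the image of $M$ in $V_p/V$ has dimension at most $mt$;\\
(ii) if $w(M)\subseteq V$, then $w\colon M\to V$ is $\Gamma$-equivariant.
\end{proposition}

Call a frame $\omega$ \emph{global} if $x_1(\omega)\in\Qb$ and $x_g(\omega)=g(x_1(\omega))$ for all $g\in\Gamma$.

\begin{proposition}\label{nonzero}
A cuspidal frame $\omega$ with $h(\omega)\neq0$ is global.
\end{proposition}

\begin{proof}
By Lemma \ref{few}, for large $n$ we can apply Proposition \ref{logs} to the function $1-x$ on $\Omega_n$, with $M=M_n$ and $m=4|\Omega|$. By (\ref{tower}) we have $t\leq|\Omega|$.

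Suppose some value of $x$ on $\Omega$ is transcendental, and let $y$ be an $N$-th root of it. The elements $1-\zeta y$, for $\zeta\in\mu_N$, are independent in $V_p/V$. So part (i) gives $N-N/p\leq4|\Omega|^2$, which is false for large $n$. Hence $x$ is algebraic on $\Omega$ and on $\Omega_n$, and part (ii) applies.

Fix $g\in\Gamma$ and put $z=g(x_1(\omega))$ and $z'=x_g(\omega)$. Choose $\eta\in\Omega_n$ above $[1,\omega]$, and put $y=g(x(\eta))$ and $y'=x(g\eta)$. Then $y^N=z$ and $y'^N=z'$. Let $\xi$ be a primitive $p$-th root of unity. By part (ii) and (\ref{tower}), for every $\zeta\in\mu_N$ the numbers
$$\frac{1-\xi\zeta y}{1-\zeta y}\quad\text{and}\quad\frac{1-\xi\zeta y'}{1-\zeta y'}$$
differ by a root of unity. Embed $\Qb$ in $\mathbf C$ and consider
$$Q(T)=\frac{(1-Ty)(T-\overline y)}{(1-Ty')(T-\overline{y'})}.$$
On the unit circle, $Q(T)=|1-Ty|^2/|1-Ty'|^2$. So $Q(\xi T)=Q(T)$ on $\mu_N$, and hence identically once $N>4$. The possible zeros $1/y$ and $\overline y$ of $Q$ lie on one open ray from the origin, while the set of zeros is stable under multiplication by $\xi$. Thus $Q$ is constant, and $y'\in\{y,1/\overline y\}$. Therefore
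\begin{equation}\label{either}
z'\in\{z,\ 1/\overline z\}.
\end{equation}

Permuting the three cusps of $\omega$ gives cuspidal frames with cross-ratios $1/x$, $1-x$ and $1-1/x$. The values of $h$ on the last two differ by $h(\omega)$, so one of them is non-zero. After replacing $x$ by $1/x$ if necessary, we may assume that this holds for $1-x$. Then (\ref{either}) also holds for $1-z$ and $1-z'$.

If $z'\neq z$, we get $1-1/\overline z=1/(1-\overline z)$. This means $\overline z^2-\overline z+1=0$, so $|z|=1$ and $z'=1/\overline z=z$, a contradiction.
\end{proof}

\begin{corollary}\label{all}
Every frame is global.
\end{corollary}

\begin{proof}
By Lemma \ref{cuspidal}, we may assume that $\omega$ is cuspidal. Choose $\eta=(H_1;a,b,c,d)$ in $\mathcal K_1(\omega)$ and put $y_g=x_g(\eta)$. Let $c'\neq c$ be a translate of $c$ under the deck group. Its coordinate in the realization attached to $g$ is $g(\xi)$, for a fixed primitive $\xi\in\mu_p$. The cuspidal frames $(H_1;c,b,a,d)$ and $(H_1;c,b,c',d)$ have cross-ratios
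$$1-y_g\quad\text{and}\quad\frac{1-y_g}{1-g(\xi)}.$$
Their values of $h$ differ by $1/(p-1)$, so one of them is global by Proposition \ref{nonzero}. In either case $y_1$ is algebraic and $y_g=g(y_1)$. It remains to recall that $x_g(\omega)=y_g^p$.
\end{proof}

We can now prove the theorem announced in the Introduction.

\begin{theorem}\label{main}
Let $F$ be a number field and let $\rho\colon\Gamma_F\to\Out(\Delta)$ be peripheral. Then $\rho$ is geometric over $F$ if and only if it is unramified outside finitely many places and geometric over $F_v$ for every $v\mid p$. In that case, any orbicurves $U_v$ over $F_v$ giving $\rho$ locally are the base changes of one orbicurve $U$ over $F$ giving $\rho$.
\end{theorem}

\begin{proof}
The conditions are necessary, because the pro-$p$ outer action is unramified at places of good reduction not dividing $p$.

Conversely, assume that they hold. By Corollary \ref{all}, the realization with cross-ratio function $x_1$ comes from a realization $\iota\colon\Delta\to\pi_1(\overline U)$ over $\Qb$. Moreover, for $\sigma\in\Gamma_F$,
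$$x_1(\sigma\omega)=x_\sigma(\omega)=\sigma(x_1(\omega)).$$
The conjugate orbicurve ${}^\sigma\overline U$ carries the realization $\sigma_*\circ\iota\circ\rho(\sigma)^{-1}$. It respects the generator $\zz$ because $\rho$ is peripheral. Its cross-ratio function is $\omega\mapsto\sigma(x_1(\sigma^{-1}\omega))$, which equals $x_1$. So Proposition \ref{rigidity} gives a unique isomorphism $m_\sigma\colon{}^\sigma\overline U\to\overline U$ such that, as outer isomorphisms,
$$m_{\sigma*}\circ\sigma_*\circ\iota=\iota\circ\rho(\sigma).$$
By uniqueness, the $m_\sigma$ satisfy the cocycle condition. They are determined by their effect on the marked points, so the descent datum is continuous. It defines an orbicurve $U$ over $F$, and the displayed identity says that its outer Galois action is $\rho$.

Finally, $x_{g_v}=g_v\circ x_1$. So $U$ and $U_v$ are related over $\Qb_p$ by a unique isomorphism of realizations. By uniqueness it is defined over $F_v$.
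\end{proof}

For the first application, let $g\geq1$. Let $\Phi$ be the pro-$2$ fundamental group of a complex affine curve $y^2=f(t)$, with $f$ separable of degree $2g+1$. Let $\tau\in\Out(\Phi)$ be the hyperelliptic involution and $\gamma\in\Phi$ a loop around the puncture.

\begin{corollary}\label{hyper}
Let $\rho\colon\Gamma_F\to\Out(\Phi)$ be continuous and unramified almost everywhere. Suppose that each $\rho(\sigma)$ commutes with $\tau$ and sends $\gamma$ to a conjugate of $\gamma^{\chi(\sigma)}$. Suppose that, for each $v\mid2$, the data $(\rho,\tau,\gamma)$ come from a curve $y^2=f_v(t)$ of degree $2g+1$ over $F_v$, with $\gamma$ the generator determined by $\zz$. Then $\rho$ comes from such a curve over $F$. In particular, $\Phi^{\mathrm{ab}}$ is the $2$-adic Tate module of a Jacobian of dimension $g$ over $F$.
\end{corollary}

\begin{proof}
The inverse image of $\langle\tau\rangle$ in $\Aut(\Phi)$ is the group $\Delta$ with orders $(2,\dots,2,\infty)$ and $r=2g+2$. The extension $\Pi_\Phi$ of $\Gamma_F$ by $\Phi$ defined by $\rho$ acts on $\Delta$ by conjugation. This gives $\rho'\colon\Gamma_F\to\Out(\Delta)$.

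Every element of order two in the free product $\Delta$ is conjugate to some $\gamma_i$, and the inertia group at the puncture is the centralizer of $\gamma$. So $\rho'$ is peripheral. It satisfies the hypotheses of Theorem \ref{main}, and therefore comes from an orbicurve over $F$. Now $\Pi_\Phi$ is a subgroup of index two in the geometrically pro-$2$ fundamental group of this orbicurve. The corresponding double cover is the required curve.
\end{proof}

The second application concerns the set $X(\A_F)^{\mathrm{Nil}}$, which equals $X(\A_F)_\infty$ whenever the latter is defined \cite{O}.

\begin{corollary}\label{kim}
Let $X$ be a hyperbolic curve of genus zero over $F$, and let $p$ be odd. The image of $X(\A_F)^{\mathrm{Nil}}$ in $\prod_{v\mid p}X(F_v)$ is $X(F)$.
\end{corollary}

\begin{proof}
Let $(P_v)\in X(\A_F)^{\mathrm{Nil}}$. By \cite{HS}, the geometrically pro-$p$ fundamental group of $X$ has a section $s$ whose localizations are the sections of the $P_v$. The projection from $X\times X$ minus the diagonal to $X$ induces an exact sequence of geometrically pro-$p$ fundamental groups \cite{MT}. Its kernel $\Delta$ is the group of $\overline X$ with one more puncture $d$. Pulling back along $s$ gives a peripheral $\rho\colon\Gamma_F\to\Out(\Delta)$.

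At each finite place $v$, this is the outer action of $X_{F_v}\setminus\{P_v\}$. So it is geometric above $p$. It is unramified almost everywhere, because $P_v$ is integral almost everywhere.

For three punctures $a,b,c$ of $\overline X$, let $f_{abc}$ be the corresponding coordinate. By Corollary \ref{all}, the cross-ratio $x_1(\Delta;a,b,c,d)$ is algebraic. Hence there is one point $P\in X(\Qb)$ at which $f_{abc}$ takes this value for all $a,b,c$. For $\sigma\in\Gamma_F$, equivariance gives
$$f_{\sigma a,\sigma b,\sigma c}(P)=\sigma(f_{abc}(P))=f_{\sigma a,\sigma b,\sigma c}(\sigma P),$$
so $P\in X(F)$. Equivariance under $g_v$ gives $P_v=P$ for every $v\mid p$. The opposite inclusion is clear.
\end{proof}

\noindent\textbf{Remark.} The hypothesis $e_r=\infty$ is essential to the method. Without a puncture, the covers carry no non-constant units, and there are no classes $\kappa_\omega$ to which Proposition \ref{logs} could be applied.

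\section{Appendix}

\subsection*{Logarithms of units}

We use the following statement.

\begin{theorem}\label{schanuel}
{\rm($p$-adic Schanuel; announced in \cite{OAI})} Let $z_1,\dots,z_n\in\mathbf C_p$ lie in the disc of convergence of the exponential and be linearly independent over $\Q$. Then
$$\trdeg_\Q\Q(z_1,\dots,z_n,\exp z_1,\dots,\exp z_n)\geq n.$$
\end{theorem}

Any $y\in\Qb_p^\times$ can be moved arbitrarily close to $1$ by replacing it with $y^ap^b$ for integers $a>0$ and $b$. The kernel of $\log$ on $V_p$ is the line spanned by $p$. Let $\mathcal L$ be the field generated over $\Qb$ by the logarithms of all non-zero algebraic numbers. We obtain two consequences.

(A) Logarithms of algebraic numbers which are linearly independent over $\Q$ are algebraically independent. So $\Qb[\log V]$ is the symmetric algebra of $(V/\langle p\rangle)\otimes\Qb$.

(B) If $y_1,\dots,y_k$ are independent in $V_p/V$, then $\trdeg_{\mathcal L}\mathcal L(y_i,\log y_i:1\leq i\leq k)\geq k$. Indeed, apply the theorem to the $y_i$ together with any finite set of algebraic numbers with independent logarithms.

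\vspace{1ex}\noindent{\it Proof of Proposition \ref{logs}.}
Since $p\in S$, the hypothesis excludes the trivial representation. For each isomorphism class $W$ of constituents, choose a basis $(b_j)$ of $W$ and a basis $(\epsilon_i)$ of $\Hom_\Gamma(W,V_S\otimes\Qb)$. Form the $u(W)\times\dim W$ matrix
$$\Lambda_W=\big(\log\epsilon_i(b_j)\big).$$
By Schur's lemma, the elements $\epsilon_i(b_j)$ for all $W,i,j$, together with $p$, are linearly independent in $V\otimes\Qb$. By (A), the entries of all the matrices $\Lambda_W$ are algebraically independent.

Write $M\otimes\Qb=\bigoplus_\nu W_\nu$ with the $W_\nu$ irreducible. Let $R_W\subseteq W^*\otimes\Qb_p$ be the row space of $\Lambda_W$, and put $R=\bigoplus_\nu R_{W_\nu}$. This space is defined over $\mathcal L$. Since $w$ satisfies reciprocity, $\log w|_M\in R$.

(i) Let $M_0$ be the kernel of $M\to V_p/V$, and let $k=\dim M/M_0$. Let $E\subseteq M^*\otimes\Qb_p$ be the annihilator of $M_0$; it is defined over $\Q$ and has dimension $k$. The functional $\log w|_M$ lies in the affine space
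$$\{\ell\in R:\ \ell|_{M_0}=\log w|_{M_0}\},$$
which is defined over $\mathcal L$ and has dimension $\dim(E\cap R)$. So (B) gives $k\leq t+\dim(E\cap R)$, that is,
$$\dim(E+R)-\dim R\leq t.$$

The entries of the $\Lambda_W$ are independent variables. We may therefore specialize the $R_W$ to arbitrary subspaces $R'_W\subseteq W^*$ of dimension $u(W)$. This preserves $\dim R$ and cannot increase $\dim(E+R)$. Hence, for every such choice, $E\cap R'$ has codimension at most $t$ in $E$, where $R'=\bigoplus_\nu R'_{W_\nu}$.

Each $R'_W$ has codimension at least $(\dim W)/m$. So we can make $m$ choices of $R'$ whose intersection is zero. This gives $k\leq mt$.

(ii) Fix a summand $W=W_\nu$. Reciprocity gives $\alpha_i\in\Qb_p$ such that, on $W$,
$$\log w=\sum\alpha_i\log\epsilon_i,\qquad\ord w=\sum\alpha_i\ord\epsilon_i.$$
Since $w(M)\subseteq V$, the numbers $\log w(b_j)$ are linear forms in the polynomial ring $\Qb[\log V]$.

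Suppose $u(W)>0$. By Cramer's rule, for each maximal minor $D$ of $\Lambda_W$, the product $D\alpha_i$ is a homogeneous polynomial of the same degree as $D$. As $u(W)<\dim W$, there are at least two maximal minors. They are determinants of generic matrices in different sets of variables, so they are irreducible and coprime. Hence every $\alpha_i$ lies in $\Qb$.

Thus $w-\sum\alpha_i\epsilon_i$ is a linear map $W\to V\otimes\Qb$; if $u(W)=0$, the sum is empty. This map is killed by $\log$ and by $\ord$, which are jointly injective on $V\otimes\Qb$ by (A). So $w=\sum\alpha_i\epsilon_i$ on $W$, and $w$ is equivariant.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AI}
Anderson, G., Ihara, Y.
\textit{Pro-$l$ branched coverings of $\mathbf P^1$ and higher circular $l$-units}. Ann. of Math. 128 (1988)

\bibitem{FM}
Fontaine, J.-M., Mazur, B.
\textit{Geometric Galois representations}. In: Elliptic curves, modular forms, and Fermat's last theorem, International Press (1995)

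\bibitem{HS}
Harari, D., Stix, J.
\textit{Descent obstruction and fundamental exact sequence}. In: The Arithmetic of Fundamental Groups, PIA 2010, pp. 147--166, Springer (2012)

\bibitem{HV}
Helm, D., Voloch, J. F.
\textit{Finite descent obstruction on curves and modularity}. Bull. London Math. Soc. 43 (2011)

\bibitem{J}
Jaulent, J.-F.
\textit{Sur l'ind\'ependance $l$-adique de nombres alg\'ebriques}. J. Number Theory 20 (1985)

\bibitem{K}
Kim, M.
\textit{Diophantine geometry and non-abelian reciprocity laws I}. In: Elliptic curves, modular forms and Iwasawa theory, pp. 311--334, Springer (2016)

\bibitem{M}
Mochizuki, S.
\textit{The local pro-$p$ anabelian geometry of curves}. Invent. Math. 138 (1999)

\bibitem{MT}
Mochizuki, S., Tamagawa, A.
\textit{The algebraic and anabelian geometry of configuration spaces}. Hokkaido Math. J. 37 (2008)

\bibitem{N}
Nakamura, H.
\textit{Galois rigidity of the \'etale fundamental groups of punctured projective lines}. J. Reine Angew. Math. 411 (1990)

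\bibitem{OAI}
OpenAI.
Preprint announcing a proof of the $p$-adic Schanuel conjecture, Theorem A (December 2026). See also \textit{Algebraic independence of $p$-adic logarithms}, Theorem 1.1. Both are cited as reported in \cite{An}.

\bibitem{O}
Overkamp, O.
\textit{Finite descent obstruction and non-abelian reciprocity}. arXiv preprint (2016)

\bibitem{PVZ}
Patrikis, S., Voloch, J. F., Zarhin, Y.
\textit{Anabelian geometry and descent obstructions on moduli spaces}. Algebra Number Theory 10 (2016)

\bibitem{P}
Poonen, B.
\textit{The $S$-integral points on the projective line minus three points via finite covers and Skolem's method}. In: Arithmetic Geometry, Number Theory, and Computation, Springer (2021)

\bibitem{Ste}
Steklov, B.
\textit{A $\mathrm{GL}_2$-characterization of the birational section conjecture over $\Q$}. arXiv:2612.15698

\bibitem{St}
Stix, J.
\textit{On the birational section conjecture with local conditions}. Invent. Math. 199 (2015)

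\bibitem{S}
Stoll, M.
\textit{Finite descent obstructions and rational points on curves}. Algebra Number Theory 1, pp. 349--391 (2007)

\bibitem{T}
Triantafillou, N.
\textit{Restriction of scalars Chabauty and the $S$-unit equation}. arXiv preprint (2020)

\bibitem{An}
\textit{The pro-$p$ anabelian geometry of number fields with a complex prime}. arXiv:2612.29355

\end{thebibliography}
\end{document}
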